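\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage,times}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\opt}{\mathrm{opt}}

\title{Reaching $k/3$ Asymptotically for Weighted $k$-Set Packing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many packing problems ask for a heaviest collection of pairwise disjoint objects. In $k$-Set Packing these objects are sets with at most $k$ elements. For unit weights, an approximation ratio of $(k+1)/3+\epsilon$ is known [Cygan, FOCS 2013]. For arbitrary weights, the best known ratio is $0.4986k+O(1)$ [Neuwohner, SODA 2023].

We close this gap up to lower order terms with a deterministic polynomial time $(k/3+O(k^{2/3}))$-approximation algorithm for arbitrary weights. It rounds a linear program into a \emph{pool} of packings. Similarly to M\"omke and Wiese for the Storage Allocation Problem, we single out the \emph{problematic} sets that the rounding fails to serve, and we add constraints under which either they have little LP mass or a second routine can exploit them. The same approach gives a $(t+1+\epsilon)$-approximation for packing weighted unions of $t$ intervals, which improves the ratio of $2t$ [Bar-Yehuda et al., SODA 2002] for every $t\ge2$.
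\end{abstract}

\section{Introduction}

Choosing a valuable collection of objects that do not overlap is a recurring task in combinatorial optimization. Its best understood instance is weighted matching, where each object is a pair of vertices. Larger objects lead to $k$-dimensional matching, to auctions in which bidders ask for bundles, and to scheduling problems in which a job occupies a resource several times.

Our main subject is \emph{Weighted $k$-Set Packing}. The input is a family $V$ of $n$ \emph{items}. Each item $v$ is a nonempty set of at most $k$ elements and has a positive integer weight $w_v$. A \emph{packing} is a subfamily of pairwise disjoint items, and we look for a packing of maximum total weight. As usual, $k$ is a constant. The problem is NP-hard for $k\ge3$.

We also consider \emph{Weighted Split Interval Packing}, i.e., maximum weight independent set in $t$-interval graphs with a given representation. Here each item is a nonempty union of at most $t$ closed intervals on the line, and the goal is the same. This generalizes Weighted $t$-Set Packing. It is harder to handle since one long interval can meet arbitrarily many disjoint items.

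For $k$-Set Packing with unit weights, local search achieves a ratio of $(k+1)/3+\epsilon$~\cite{Cyg13,FY14}. With weights, Berman's ratio of $(k+1)/2+\epsilon$~\cite{Ber00} stood for twenty years. Neuwohner showed that improvements of logarithmic size with respect to a fixed power of the weights cannot beat $k/2$~\cite{Neu22}. She then passed this threshold with a ratio of $0.4986k+O(1)$~\cite{Neu23}, which is the best bound that we are aware of for large $k$. It has remained open whether the leading constant $1/3$ can be attained with weights. For split intervals, the best ratio that we are aware of is the $2t$ of Bar-Yehuda, Halld\'orsson, Naor, Shachnai, and Shapira~\cite{BHNSS06}.

\subsection{Our contribution}

We show that the constant $1/3$ can be attained with arbitrary weights. Our plan resembles the way in which M\"omke and Wiese round their LP for stair-blocks in the Storage Allocation Problem~\cite{MW20}. They sample a partial solution from the LP and call a placement of a task \emph{problematic} if the sample almost always blocks it. Their LP has extra constraints, which ensure that either the problematic placements carry little profit or a second routine, applied without the large tasks, does well. We use a similar dichotomy, with two differences. The extra constraints are generated on demand, and the second routine repairs the distribution from which we sample instead of producing a rival solution.

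Given a solution $x$ to the standard LP, we maintain a \emph{pool}, which is a long list of packings. Each item $v$ may appear in at most a $\theta x_v$-fraction of them, for some $\theta$ slightly below $3/k$. An item that is below its quota is \emph{problematic}. Due to the quotas, every item meets fewer than three items of a packing in the pool on average. Hence, in some of the packings a problematic item has at most two blockers. Unweighted local search can exploit such items if there are many of them. If it fails, we obtain a valid inequality. Then either $x$ violates this inequality, or the problematic items have little LP mass.

Little mass can still mean much weight. Therefore, we lower the quotas in several phases. This gives most items a small surplus, from which we serve the remaining problematic items, and their mass drops exponentially in the number of phases. This suffices for weights in a range that is exponential in $k^{1/3}$. Finally, we split the input into such ranges, sample from their pools independently, and remove the few conflicts.

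\begin{thm}\label{thm:sets}
There is a deterministic polynomial time $(k/3+O(k^{2/3}))$-approximation algorithm for Weighted $k$-Set Packing. More precisely, for each fixed integer $L\ge6$ there is one with ratio
\[
\frac{k+27L^2}{3\,(1-5/L)} .
\]
\end{thm}

The gain is asymptotic, and we have kept the constants simple. With $L=25$ the ratio is below $0.49k$ for $k\ge10^5$. For small $k$ the earlier algorithms remain better, and we leave open whether the ratio $(k+1)/3+\epsilon$ can be matched exactly.

For split intervals, the LP mass around an item is bounded only on average. We therefore give each item a priority that falls as the item appears more often in the pool. The problematic items are now those that are held back mainly by a single blocker and that are large compared to it. They play the role of the \emph{jammed} tasks in~\cite{MW20}: only constantly many of them can share a blocker, so we can enumerate them.

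\begin{thm}\label{thm:intervals}
For all fixed $t$ and $\epsilon>0$ there is a deterministic polynomial time $(t+1+\epsilon)$-approximation algorithm for Weighted Split Interval Packing.
\end{thm}

\subsection{Other related work}

For unit weights, Hurkens and Schrijver obtained $k/2+\epsilon$~\cite{HS89}. Halld\'orsson reached $(k+2)/3$ in quasi-polynomial time~\cite{Hal95}, using the small dense subgraphs of Berman and F\"urer~\cite{BF94}. Sviridenko and Ward made this polynomial via color coding~\cite{SW13}, and our Lemma~\ref{lem:two} is a simple form of their search. With weights, there are ratios of $k-1+\epsilon$~\cite{AH98} and $2(k+1)/3+\epsilon$~\cite{CH01} that precede~\cite{Ber00}, and Thiery and Ward obtained $1.786$ for $k=3$~\cite{TW23}. For large $k$, ratios below $k/12$ are ruled out unless $\mathrm{NP}\subseteq\mathrm{BPP}$~\cite{LST25}, and this carries over to split intervals. See~\cite{BMNW15,KT14} for more on split intervals and related graph classes.

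Chan and Lau showed that the standard LP for $k$-Set Packing has integrality gap $k-1+1/k$. For unit weights, they turned a local search analysis into a gap of $(k+1)/2$ for the LP with clique constraints~\cite{CL12}. Our inequalities arise from local search in a similar way. Decomposing a scaled LP solution into integral ones is a classical rounding method, see, e.g.,~\cite{BGNS01,Par11}, and generating constraints from failed rounding attempts goes back to~\cite{CFLP00}. Singer and Thiery combined randomly shifted weight classes with unweighted local search for matroid intersection~\cite{ST25}. In Section~\ref{sec:intervals} we charge an item to its heaviest blocker as Berman does~\cite{Ber00}, and the resulting bound is reminiscent of the fractional version of Reed's conjecture~\cite{MR02}.

\section{Overview}

We now state the main lemmas and derive both theorems from them. Assume that $n\ge2$. Let $\opt$ be the optimal weight and let $w_{\max}:=\max_v w_v$. For a vector $y$ and $A\subseteq V$ we write $y(A):=\sum_{v\in A}y_v$. Let $N[v]$ be the set of items that intersect $v$, including $v$ itself. For a packing $S$ and $T\subseteq V$, the \emph{blockers} $B_S(T)$ are the items of $S$ that intersect some item of $T$, and we write $B_S(u):=B_S(\{u\})$. \emph{Inserting} a packing $T$ into $S$ means replacing $S$ by the packing $(S\setminus B_S(T))\cup T$.

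The \emph{anchors} of an item are its elements in the case of set packing, and the left endpoints of its intervals in the case of split intervals. A \emph{fractional packing} is a rational vector $x\ge0$ such that $\sum_{v\ni e}x_v\le1$ for every anchor $e$ of every item. It is \emph{$Q$-integral} if $Qx$ is integral. In the case of set packing, each fractional packing satisfies
\begin{equation}\label{eq:degree}
x(N[v])\le k\qquad\text{for all }v\in V.
\end{equation}

An inequality $\alpha\cdot z\le\beta$ with $\alpha\ge0$ is \emph{valid} if the incidence vector of every packing satisfies it. It is a \emph{cut for $x$} if in addition $\alpha\cdot x>\beta$. Since $\alpha\ge0$, a cut for some $x'\le x$ is also a cut for $x$. The encoding length of all our cuts is bounded by a polynomial in $n$ that does not depend on $x$.

\begin{lem}\label{lem:cut}
Suppose that a polynomial time routine, given any fractional packing $x$ with $w\cdot x\ge w_{\max}$, returns a cut for $x$ or a packing of weight at least $w\cdot x/r$. Then there is a polynomial time $r$-approximation algorithm.
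\end{lem}

\begin{proof}
For an integer $W\ge w_{\max}$, let $K_W$ be the polytope defined by the constraints of a fractional packing, by $w\cdot z\ge W$, and by all valid inequalities within our bound on the encoding length. It is nonempty if $W\le\opt$. Given a separation oracle, the ellipsoid method finds a point of such a polytope or reports that it is empty, in polynomial time~\cite{GLS88}. We answer a query by a violated constraint of the first two kinds if there is one, and otherwise we call the routine. If the routine returns a packing, we stop with a weight of at least $W/r$. On a point of $K_W$ it must do so. Hence, we either succeed or learn that $W>\opt$. We succeed for $W=w_{\max}$ and fail for $W=w(V)+1$. Binary search finds a value $W$ for which we succeed while we fail for $W+1$, and then $W\ge\opt$.
\end{proof}

\begin{defn}
A \emph{pool} is a list $(S_1,\dotsc,S_M)$ of packings. The \emph{count} $c_v$ of an item $v$ is the number of indices $i$ with $v\in S_i$, and its \emph{frequency} is $p_v:=c_v/M$.
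\end{defn}

Consider now set packing. We will change the packings in a pool by the following operation. Let $S$ be a packing in which a subset $S^*\subseteq S$ is \emph{protected}. An \emph{exchange} for $(S,S^*)$ is a packing $T$ with
\[
T\cap S=\emptyset,\qquad |B_S(T)\cap S^*|<|T|,\qquad |B_S(T)\setminus S^*|\le2 .
\]
Thus, inserting $T$ adds more items than it removes protected ones, and it removes at most two unprotected items. The weights play no role here. Our structural lemma says that without an exchange, few disjoint candidates can have fewer than three blockers.

\begin{lem}[Structural lemma]\label{lem:structure}
Let $S$ be a packing, $S^*\subseteq S$, and $U\subseteq V$ with $U\cap S\subseteq S^*$. In time $n^{O(k)}$ we can find an exchange $T\subseteq U$ for $(S,S^*)$ or conclude that the following inequality is valid:
\begin{equation}\label{eq:cut}
\sum_{u\in U}\max\{0,\,3-|B_S(u)|\}\,z_u\le4|S^*| .
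\end{equation}
\end{lem}

Using it, we compute a pool that serves all items, except for an exponentially small part of the LP mass. For an integer $L\ge6$ we define $\theta:=3/(k+27L^2)$.

\begin{lem}\label{lem:pool}
Let $x$ be a $Q$-integral fractional packing, where $Q$ is a multiple of $3$. In time $(QL)^{O(1)}n^{O(k)}$ we can compute a cut for $x$, or a pool and a set $U\subseteq V$ such that
\begin{itemize}\itemsep0pt
\item $p_v\le\theta x_v$ for each $v\in V$,
\item $p_v\ge(1-1/L)\,\theta x_v$ for each $v\in V\setminus U$, and
\item $x(U)\le3^{-L}x(V)$.
\end{itemize}
\end{lem}

The weights enter only in the last step, where we apply Lemma~\ref{lem:pool} to each weight class separately.

\begin{lem}\label{lem:classes}
Given a fractional packing $x$ with $w\cdot x\ge w_{\max}$, in polynomial time we can compute a cut for $x$ or a packing of weight at least $(1-5/L)\,\theta\,w\cdot x$.
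\end{lem}

Lemmas~\ref{lem:cut} and~\ref{lem:classes} give the explicit ratio in Theorem~\ref{thm:sets}. For $L:=\max\{10,\lceil k^{1/3}\rceil\}$ we have $1/(1-5/L)\le1+10/L$, so the ratio is $k/3+O(k/L+L^2)=k/3+O(k^{2/3})$.

\subsection{Split intervals}

For split intervals we can serve every item, and so we need no weight classes. Assume that $\epsilon\le1/20$ and $1/\epsilon\in\N$. We define $\theta':=1/((1+6\epsilon)(t+1))$.

\begin{lem}\label{lem:intervals}
Let $Q:=n/\epsilon$ and let $x$ be a $Q$-integral fractional packing for an instance of Weighted Split Interval Packing. In time $t^{O(1)}(n/\epsilon)^{O(1/\epsilon^2)}$ we can compute a cut for $x$ or a pool with $p_v\ge(1-\epsilon)\theta'x_v$ for each $v\in V$.
\end{lem}

Given any fractional packing $x$ with $w\cdot x\ge w_{\max}$, we round its entries down to multiples of $1/Q$. This loses at most $nw_{\max}/Q\le\epsilon\,w\cdot x$. Then Lemma~\ref{lem:intervals} yields a cut or a pool whose heaviest packing has weight at least $w\cdot p\ge(1-\epsilon)^2\theta'\,w\cdot x$. By Lemma~\ref{lem:cut} we obtain a ratio of $(1+O(\epsilon))(t+1)$, and Theorem~\ref{thm:intervals} follows by rescaling $\epsilon$.

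\section{Structural lemma}\label{sec:structure}

The main case of Lemma~\ref{lem:structure} concerns candidates with two protected blockers. We treat it first, with the technique of~\cite{BF94,SW13}.

\begin{lem}\label{lem:two}
Let $S^*$ be a packing and let $F$ be a family of items that each have exactly two blockers in $S^*$. In time $n^{O(k)}$ we can find a packing $T\subseteq F$ with $|B_{S^*}(T)|<|T|$ or conclude that every packing $O\subseteq F$ satisfies $|O|\le2|S^*|$.
\end{lem}

\begin{proof}
We view $F$ as a loopless multigraph on the vertex set $S^*$, in which each item is an edge between its two blockers. Let $R:=\lceil\log_2n\rceil+3$ and $m:=4R+2$. A walk is \emph{good} if it has at most $m$ edges, these edges are pairwise disjoint items, and there is a set $Z\subseteq S^*$ with $|Z|\le2$ that the walk visits at least $|Z|+2$ times (counting its start and its end). A good walk with $h$ edges has $h+1$ positions, and so it contains at most $h+1-(|Z|+2)+|Z|=h-1$ distinct vertices. Hence, its edges form a packing $T$ as desired.

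We claim that a good walk exists if some packing $O\sub\subseteq F$ has more than $2|S^*|$ items. In the multigraph of $O$, repeatedly delete vertices of degree at most $2$. This cannot delete all edges, so we are left with a nonempty subgraph of minimum degree at least $3$. Grow a breadth-first search tree in it from any root. Suppose that at most one non-tree edge is incident to a vertex of depth less than $R$. Then each such vertex has a child, and all but at most two of them have at least two children. Thus, in the $R$ steps from depth $0$ to depth $R$, the number of vertices per depth never decreases, and it at least doubles in all but two steps. This gives $2^{R-2}>n$ vertices, a contradiction.

So there are two non-tree edges whose endpoints have depth at most $R$. Together with the tree paths from these endpoints to the root, they form a connected graph with at most $m$ edges and one more edge than vertices. Repeatedly deleting vertices of degree $1$ preserves these properties. Afterwards, all degrees are $2$, except for one vertex of degree $4$ or two vertices of degree $3$. Let $Z$ be the set of exceptional vertices. An Euler trail that starts and ends in $Z$ visits $Z$ exactly $|Z|+2$ times, so it is a good walk.

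It remains to find a good walk if there is one. We use color coding~\cite{AYZ95}: for a ground set of size $N$ and an integer $s$, in time $2^{O(s)}N^{O(1)}$ one can compute a family of colorings with $s$ colors such that each set of at most $s$ elements receives distinct colors in one of them. We apply this to the at most $kn$ elements with $s:=km$. For each coloring and each $Z$, a dynamic program finds all reachable states of the form (current vertex, number of edges, number of visits to $Z$, set of used colors). A transition appends an edge whose item contains no used color. Every walk obtained in this way consists of pairwise disjoint items. Conversely, the items of a good walk contain at most $s$ elements, so the walk is feasible for one of the colorings. The running time is $2^{O(km)}(kn)^{O(1)}=n^{O(k)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:structure}]
Only items $u\in U$ with $|B_S(u)|\le2$ contribute to~\eqref{eq:cut}. For $j\in\{0,1,2\}$ let $F_j$ be the set of those with exactly $j$ protected blockers. Note that an item of $U\cap S$ is protected and is its own only blocker, so it lies in $F_1$.

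If there is an item $u\in F_0$, then $\{u\}$ is an exchange. Next, suppose that two disjoint items $u,u'\in F_1$ have the same protected blocker $v$. Both intersect $v$, so neither equals $v$, and hence neither lies in $S$. Each has at most one unprotected blocker, so $\{u,u'\}$ is an exchange. Finally, we apply Lemma~\ref{lem:two} to $S^*$ and $F_2$. If it returns a packing, then this is an exchange, since the items of $F_2$ have no unprotected blockers.

Suppose that we find no exchange. Then $F_0=\emptyset$. Every packing contains at most $|S^*|$ items of $F_1$, each with coefficient at most $2$, and at most $2|S^*|$ items of $F_2$, each with coefficient $1$. Hence,~\eqref{eq:cut} is valid.
\end{proof}

\section{Compute pool}\label{sec:pool}

This section contains the proof of Lemma~\ref{lem:pool}. We define $J:=L^2$ and $a_v:=Qx_v$ for each item $v$. Our pool has
\[
M:=JQ/\theta=JQ(k+27J)/3
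\]
packings, which are initially empty. Note that $M$ and all $a_v$ are integers.

\paragraph{The algorithm.}
We run phases $\ell=0,\dotsc,L-1$. In phase $\ell$, the \emph{quota} of item $v$ is $q_v:=(J-\ell)a_v$. At any moment, $v$ is \emph{problematic} if $c_v<q_v$ and \emph{protected} if $c_v\le q_v$. In particular, problematic items are protected. For each packing $S_i$ we call Lemma~\ref{lem:structure}, where $U$ is the set of currently problematic items and $S^*$ is the set of currently protected items of $S_i$. If a call finds an exchange, we insert it into $S_i$, update the counts, and start over. The phase ends when no call finds an exchange. At this point we have a valid inequality~\eqref{eq:cut} for each $S_i$. If $x$ violates one of them, we return it as a cut. Otherwise, we continue with the next phase.

A count is increased only when it is below the quota. Thus, we always have $c_v\le Ja_v$, i.e.,
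\begin{equation}\label{eq:cap}
p_v\le Ja_v/M=\theta x_v .
\end{equation}
The \emph{deficit} of the pool is $\sum_v\max\{0,q_v-c_v\}$. Inserting an exchange $T$ lowers it by one for each item of $T$ and raises it by one for each protected blocker. An unprotected blocker has $c_v\ge q_v+1$, so its removal creates no deficit. Therefore, each exchange lowers the deficit by at least one. A phase thus has at most $JQn$ exchanges, which gives the claimed running time.

Assume from now on that no cut is found. Let $U_\ell$ and $P_\ell$ be the sets of problematic and protected items at the end of phase $\ell$. We bound each in terms of the other.

\begin{lem}\label{lem:few-problematic}
For each phase $\ell$ we have $x(U_\ell)\le\frac{4}{27J}\,x(P_\ell)$.
\end{lem}

\begin{proof}
At the end of the phase, $x$ satisfies~\eqref{eq:cut} for each $S_i$, and hence
\[
\sum_{u\in U_\ell}\bigl(3-|B_{S_i}(u)|\bigr)x_u\le4|S_i\cap P_\ell| .
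\]
We average this over $i$. By~\eqref{eq:degree} and~\eqref{eq:cap}, the average of $|B_{S_i}(u)|$ is $p(N[u])\le\theta k$, and the average of $|S_i\cap P_\ell|$ is $p(P_\ell)\le\theta x(P_\ell)$. We obtain $(3-\theta k)\,x(U_\ell)\le4\theta\,x(P_\ell)$. The claim follows since $3-\theta k=27J\theta$.
\end{proof}

\begin{lem}\label{lem:few-protected}
For each phase $\ell\ge1$ we have $x(P_\ell)\le(2J+1)\,x(U_{\ell-1})$.
\end{lem}

\begin{proof}
When phase $\ell$ starts, only items $v\in U_{\ell-1}$ contribute to the deficit, each by at most $Ja_v$. So the phase has at most $J\,a(U_{\ell-1})$ exchanges, and each of them removes at most two unprotected items.

Consider an item $v\in P_\ell\setminus U_{\ell-1}$ and its quota $q_v$ in phase $\ell$. Its count starts at $q_v+a_v$ or higher, ends at $q_v$ or lower, and changes by at most one per exchange. Thus, $v$ is removed at least $a_v$ times while it is unprotected. Summing over these items gives $a(P_\ell\setminus U_{\ell-1})\le2J\,a(U_{\ell-1})$. We add $a(U_{\ell-1})$ and divide by $Q$.
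\end{proof}

Lemma~\ref{lem:few-problematic} shows that $x(U_0)\le x(V)/3$. For $\ell\ge1$, the two lemmas and $J\ge4$ yield
\[
x(U_\ell)\le\frac{4(2J+1)}{27J}\,x(U_{\ell-1})\le\frac13\,x(U_{\ell-1}).
\]
We return the final pool and $U:=U_{L-1}$. Then $x(U)\le3^{-L}x(V)$. Each item $v\notin U$ has $c_v\ge(J-L+1)a_v\ge(1-1/L)Ja_v$, which means that $p_v\ge(1-1/L)\theta x_v$. Together with~\eqref{eq:cap}, this proves Lemma~\ref{lem:pool}.

\section{Combining the weight classes}\label{sec:classes}

We turn to Lemma~\ref{lem:classes}. Let $Q:=3Ln$ and obtain $\bar x$ by rounding the entries of $x$ down to multiples of $1/Q$. Since $w_{\max}\le w\cdot x$, we have
\begin{equation}\label{eq:round}
w\cdot\bar x\ge w\cdot x-nw_{\max}/Q\ge\Bigl(1-\frac1{3L}\Bigr)w\cdot x .
\end{equation}
Let $\ell_v:=\lfloor\log_2w_v\rfloor$. For an offset $\sigma\in\{0,\dotsc,L-1\}$, we put item $v$ into the class with index $\lfloor(\ell_v+\sigma)/L\rfloor$. The weights within a class differ by a factor of less than $2^L$. For each offset and each of its nonempty classes $C$, we apply Lemma~\ref{lem:pool} to the vector $\bar x^C$ that agrees with $\bar x$ on $C$ and is zero elsewhere. If one of these calls returns a cut, then it is a cut for $x$ and we are done. Assume that all of them return pools.

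\paragraph{Profit of one class.}
Let $U$ be the exceptional set for a class $C$. Then $\sum_{v\in U}w_v\bar x^C_v\le2^L3^{-L}\,w\cdot\bar x^C$. For $L\ge6$ we have $(2/3)^L\le2/(3L)$. Hence, a uniformly random packing from the pool of $C$ has expected weight at least
\begin{equation}\label{eq:class}
\Bigl(1-\frac1L\Bigr)\Bigl(1-\frac2{3L}\Bigr)\theta\,w\cdot\bar x^C\ge\Bigl(1-\frac5{3L}\Bigr)\theta\,w\cdot\bar x^C .
\end{equation}

\paragraph{The rounding algorithm.}
We choose $\sigma$ uniformly at random. Then, independently for each class, we choose a uniformly random packing from its pool. Let $Y$ be the union of these packings. Two distinct items of $Y$ can intersect only if they lie in different classes. From each such pair we delete the lighter item. This leaves a packing of weight at least
\[
\Psi:=w(Y)-\sum_{\{u,v\}}\min\{w_u,w_v\},
\]
where the sum ranges over the intersecting pairs of distinct items in $Y$.

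Consider two distinct intersecting items $u,v\in V$ with $w_u\le w_v$ and let $d:=\ell_v-\ell_u$. They lie in different classes with probability at most $d/L$. For each offset that separates them, both belong to $Y$ with probability at most $\theta^2\bar x_u\bar x_v$. Moreover, $w_u\le2^{1-d}w_v$, and $d\,2^{1-d}\le1$ for every integer $d\ge0$. So the expected contribution of this pair to the sum is at most $\theta^2\bar x_u\bar x_vw_v/L$. Using~\eqref{eq:degree} and $\theta k\le3$, the expected value of the whole sum is at most
\[
\frac{\theta^2}{L}\sum_{v\in V}w_v\bar x_v\,\bar x(N[v])\le\frac{3}{L}\,\theta\,w\cdot\bar x .
\]
With~\eqref{eq:class} and~\eqref{eq:round} we conclude that
\[
\mathbb{E}[\Psi]\ge\Bigl(1-\frac{14}{3L}\Bigr)\theta\,w\cdot\bar x\ge\Bigl(1-\frac5L\Bigr)\theta\,w\cdot x .
\]

To derandomize, we try all offsets. For a fixed offset, $\Psi$ is a sum of polynomially many terms that each depend on the choices for at most two classes. So we can compute its conditional expectations and fix the classes one at a time without decreasing the expectation. This proves Lemma~\ref{lem:classes}, and with it Theorem~\ref{thm:sets}.

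\section{Compute pool for split intervals}\label{sec:intervals}

It remains to prove Lemma~\ref{lem:intervals}. We discard all items with $x_v=0$, so $a_v:=Qx_v$ is a positive integer for each remaining item. We define $\lambda:=1+\epsilon$ and $\mu:=\lambda^2$. Let $J$ be the smallest integer with $\lambda^{\epsilon^2J}\ge nQ/\epsilon$, so that $\lambda^J=(n/\epsilon)^{O(1/\epsilon^2)}$. The pool has $M:=JQ/\theta'$ packings, which are initially empty. Note that $M$ is an integer since $Q$ is a multiple of $1/\epsilon$.

\paragraph{The algorithm.}
An item $v$ is \emph{open} if $c_v<Ja_v$. Its \emph{priority} is
\[
\omega_v:=\lambda^{J-\lfloor c_v/a_v\rfloor}.
\]
An \emph{improvement} for a packing $S$ of the pool is a packing $T$ of at most $1/\epsilon$ open items with $\omega(T)>\mu\,\omega(B_S(T))$. As long as some packing of the pool has an improvement, we find one by enumeration, insert it, and update the priorities. Only open items are inserted, so we always have $c_v\le Ja_v$ and hence $p_v\le\theta'x_v$.

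To bound the running time, consider the potential $\sum_v\sum_{j=0}^{c_v-1}\lambda^{J-\lfloor j/a_v\rfloor}$. It grows by $\omega_v$ when $c_v$ increases by one, and it drops by at most $\lambda\omega_v$ when $c_v$ decreases by one. An item of $T\cap S$ keeps its count, and $0\ge\omega_v-\lambda\omega_v$. So an improvement raises the potential by at least
\[
\omega(T)-\lambda\,\omega(B_S(T))\ge(1-1/\lambda)\,\omega(T)\ge\epsilon,
\]
where we use that open items have priority at least $\lambda$. The potential never exceeds $nQJ\lambda^J$, so the procedure stops within the claimed time. In the sequel, all quantities refer to the final pool.

\paragraph{Jammed items.}
Fix a packing $S$ of the pool. Each open item $u$ has a blocker in $S$, since otherwise $\{u\}$ would be an improvement. Let $b(u)$ be a blocker of maximum priority and define
\[
g_u:=\omega_u-\mu\,\omega\bigl(B_S(u)\setminus\{b(u)\}\bigr).
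\]
We say that an open item $u$ is \emph{jammed at $v$} if $b(u)=v$ and $g_u>\epsilon\mu\,\omega_v$.

\begin{lem}\label{lem:jammed}
For each $v\in S$ the following inequality is valid:
\begin{equation}\label{eq:jammed}
\sum_{u\text{ jammed at }v}g_uz_u\le\mu\,\omega_v .
\end{equation}
\end{lem}

\begin{proof}
Let $T$ be a packing of at most $1/\epsilon$ items that are jammed at $v$. It is not an improvement, so
\[
\omega(T)\le\mu\,\omega(B_S(T))\le\mu\,\omega_v+\mu\sum_{u\in T}\omega\bigl(B_S(u)\setminus\{v\}\bigr),
\]
i.e., $g(T)\le\mu\,\omega_v$. This is impossible if $|T|=1/\epsilon$. Hence, every packing contains fewer than $1/\epsilon$ items that are jammed at $v$, and the bound applies to them.
\end{proof}

If $x$ violates~\eqref{eq:jammed} for some packing $S$ of the pool and some $v\in S$, we return this cut. Assume that it does not. We show that then the pool is as required.

\paragraph{Obtained frequencies.}
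For items $u,v$ we define
\[
\gamma_{uv}:=\frac{\omega_v}{\omega_u+\omega_v}\qquad\text{and}\qquad\pi_v:=\omega_v^{\epsilon}.
\]
Intuitively, a blocker $v$ is responsible for a share $\gamma_{uv}$ of blocking $u$. Since $\gamma_{uv}+\gamma_{vu}=1$, each intersecting pair is paid for once rather than twice, and this turns $2t$ into $t$. Let $X:=\sum_vx_v\pi_v$ and let $X^\circ$ be the same sum restricted to the open items.

\begin{lem}\label{lem:pairs}
We have $\Gamma:=\sum_u\sum_{v\in N[u]}x_ux_v\pi_u\gamma_{uv}\le\lambda tX$.
\end{lem}

\begin{proof}
Consider items $u,v$ with $\rho:=\omega_v/\omega_u\ge1$. Since $\rho^\epsilon\le1+\epsilon\rho$, we have
\[
\pi_u\gamma_{uv}+\pi_v\gamma_{vu}=\pi_u\,\frac{\rho+\rho^\epsilon}{1+\rho}\le\lambda\pi_u=\lambda\min\{\pi_u,\pi_v\}.
\]
By symmetry, $\Gamma\le\frac\lambda2\sum_u\sum_{v\in N[u]}x_ux_v\min\{\pi_u,\pi_v\}$. Let $A(u)$ be the set of items that contain an anchor of $u$, so $x(A(u))\le t$. If $u$ and $v$ intersect, then $v\in A(u)$ or $u\in A(v)$. Thus, the double sum is at most $2\sum_ux_u\pi_u\,x(A(u))\le2tX$.
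\end{proof}

\begin{lem}\label{lem:open}
We have $X^\circ\le(1-\epsilon)X$.
\end{lem}

\begin{proof}
Fix a packing $S$ of the pool and an open item $u$, and let $b:=b(u)$. Since $b$ has the largest priority among the blockers of $u$,
\[
\mu\sum_{v\in B_S(u)}\gamma_{uv}\ge\frac{\mu\,\omega(B_S(u))}{\omega_u+\omega_b}=\frac{\mu\,\omega_b+\omega_u-g_u}{\omega_u+\omega_b}\ge1-\frac{g_u}{\omega_u+\omega_b}.
\]
If $u$ is not jammed, then the last fraction is at most $\epsilon\mu$. If $u$ is jammed, then with $\rho:=\omega_u/\omega_b$ we have
\[
\pi_u\,\frac{g_u}{\omega_u+\omega_b}=\pi_b\,\frac{g_u}{\omega_b}\cdot\frac{\rho^\epsilon}{1+\rho}\le\pi_b\,\frac{g_u}{\omega_b}.
\]
We multiply the first inequality by $x_u\pi_u$ and sum over the open items $u$. Since $x$ satisfies~\eqref{eq:jammed}, the fractions of the items jammed at $v$ contribute at most $\mu\pi_v$ in total. Therefore,
\[
(1-\epsilon\mu)X^\circ\le\mu\sum_{u\text{ open}}x_u\pi_u\sum_{v\in B_S(u)}\gamma_{uv}+\mu\sum_{v\in S}\pi_v .
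\]
We average over the packings $S$ of the pool. Using $p_v\le\theta'x_v$ and Lemma~\ref{lem:pairs}, we get
\[
(1-\epsilon\mu)X^\circ\le\mu\theta'(\Gamma+X)\le\lambda^3\theta'(t+1)X=\frac{\lambda^3}{1+6\epsilon}\,X .
\]
For $\epsilon\le1/20$ we have $\lambda^3\le1+3.16\epsilon$ and $(1-\epsilon)(1-\epsilon\mu)(1+6\epsilon)\ge(1-2.11\epsilon)(1+6\epsilon)\ge1+3.25\epsilon$. The claim follows.
\end{proof}

An item $v$ that is not open has $\pi_v=1$, and $x_v\le1$. So Lemma~\ref{lem:open} gives $\epsilon X\le X-X^\circ\le n$. Every item $v$ has $x_v\ge1/Q$, and hence
\[
\lambda^{\epsilon(J-\lfloor c_v/a_v\rfloor)}=\pi_v\le QX\le nQ/\epsilon\le\lambda^{\epsilon^2J}.
\]
This shows that $c_v\ge(1-\epsilon)Ja_v$, i.e., $p_v\ge(1-\epsilon)\theta'x_v$. Lemma~\ref{lem:intervals} and Theorem~\ref{thm:intervals} follow.

\end{document}
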